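\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SH}{{\rm SH}}
\newcommand{\SI}{{\rm SI}}
\newcommand{\MP}{{\rm MP}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\E}{{\cal E}}
\newcommand{\T}{{\cal T}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{corollary}[proposition]{Corollary}

\title{Strong convergence of Kleinian groups: compressible boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
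We show that end invariants are coordinates for the strong topology on the hyperbolic structures of every compact, orientable, hyperbolizable $3$-manifold $M$ with non-abelian fundamental group. Anderson and Lecuire proved this for incompressible boundary. Here the ends may be both compressible and degenerate, and cusps are allowed. We deduce that the space of isotopy classes of hyperbolic structures is an absolute retract, and that $\SH(\pi_1(M))$ is locally contractible, with neither bumping nor self-bumping. We also determine when $\Out(\pi_1(M))$ acts properly discontinuously.
\end{abstract}

\section{Introduction and statement of results}

A finitely generated Kleinian group is determined by the topology of its quotient manifold and by its end invariants. This classification does not say how the groups fit together, and the answer depends on the notion of convergence. In the algebraic topology, components of the interior of a deformation space can bump \cite{AC}, a component can bump into itself \cite{McM}, and local connectivity can fail \cite{Br,Mag}. The strong topology, in which the quotient manifolds are also required to converge, is better behaved.

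Let $M$ be a compact, oriented, hyperbolizable $3$-manifold with non-abelian fundamental group. We write $\SH(\pi_1(M))$ for the space of conjugacy classes of discrete faithful representations $\pi_1(M)\to{\rm PSL}(2,\mathbb C)$, with the strong topology. The subset $\SH(M)$ consists of the holonomies of complete hyperbolic metrics on ${\rm int}(M)$. The isotopy classes of these metrics form a space $\SI(M)$, and the geometrically finite, minimally parabolic ones form a subset $\MP(M)$. Let $\Mod_0(M)$ be the group of isotopy classes of orientation-preserving diffeomorphisms homotopic to the identity. It is trivial when $\partial M$ is incompressible.

For incompressible $\partial M$, Anderson and Lecuire \cite{AL} parametrized $\SH(M)$ by end invariants, and deduced that $\SH(\pi_1(M))$ is locally connected and has no self-bumping. Brock, Bromberg, Canary and Minsky \cite{BBCM} described how ending laminations of surface groups behave under algebraic convergence. For compressible boundary, Dular \cite{Du} recently parametrized the geometrically finite part of $\SI(M)$ by conformal boundaries, combining \cite{AL} with work of Lecuire \cite{Le}. To our knowledge, the case of compressible manifolds with degenerate ends has remained open, even for handlebodies.

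We remove all these restrictions. The parametrization is Theorem \ref{main} below, and it has the following consequences.

\begin{theorem}\label{local}
The space $\SH(\pi_1(M))$ is locally contractible. Its components are the sets $\SH(M')$, where $M'$ runs over the marked, oriented manifolds homotopy equivalent to $M$. Each is aspherical, with fundamental group $\Mod_0(M')$. In every connected open set, the geometrically finite, minimally parabolic representations form a connected dense subset.
\end{theorem}

Theorem \ref{local} comes from a global statement about the space of metrics.

\begin{theorem}\label{retract}
The space $\SI(M)$ is a finite-dimensional absolute retract. In particular it is contractible. Moreover, there is a homotopy $H_t:\SI(M)\to\SI(M)$ such that $H_0$ is the identity and $H_t$ takes values in $\MP(M)$ for every $t>0$.
\end{theorem}

Local contractibility and contractibility go beyond the conclusions of \cite{AL} even when $\partial M$ is incompressible.

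Anderson and Lecuire also showed that the modular group acts properly discontinuously when $\partial M$ is incompressible and $M$ is not an $I$-bundle over a closed surface. We find the exact list of exceptions. Since these spaces need not be locally compact, we call an action \emph{properly discontinuous} if, whenever $\{\rho_n\}$ and $\{\phi_n\cdot\rho_n\}$ both converge, the $\phi_n$ take finitely many values.

\begin{theorem}\label{proper}
The group $\Out(\pi_1(M))$ acts properly discontinuously on $\SH(\pi_1(M))$ if and only if $\pi_1(M)$ is neither free nor the fundamental group of a closed orientable surface.
\end{theorem}

\subsection{Outline of the paper}

The end invariants of $x\in\SI(M)$ consist of a multicurve on $\partial M$ and, on each complementary component, a hyperbolic metric or a filling lamination. Following \cite{AL}, we call such an object a \emph{gallimaufry}. A sequence of gallimaufries converges if lengths converge where the limit has a metric, and subsurface projections converge where the limit has a lamination. The use of subsurface projections follows \cite{BBCM} and differs from the formulation in \cite{AL}. Precise definitions, including that of an admissible gallimaufry, are in Section \ref{background}.

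\begin{theorem}\label{main}
Let $M$ be a compact, oriented, hyperbolizable $3$-manifold with non-abelian fundamental group, and let $\E(x)$ denote the end invariants of $x\in\SI(M)$. A sequence $\{x_n\}$ converges to $x$ in $\SI(M)$ if and only if $\{\E(x_n)\}$ converges to $\E(x)$. Thus $\E$ is a homeomorphism onto the space of admissible gallimaufries, and $\SH(M)$ is the quotient of that space by the covering action of $\Mod_0(M)$.
\end{theorem}

We use the Tameness, Ending Lamination and Density Theorems, but no result of \cite{AL}.

In Section \ref{drilling} we remove a link from a core to make the boundary incompressible, at the price of variable negative curvature. The idea goes back to Canary \cite{Ca1}. We choose the link so that its complement is also acylindrical. In Section \ref{cores} we show that a large core of a strong limit is unknotted in the approximating manifolds. This refines the stability of the homeomorphism type studied by Canary and Minsky \cite{CMi}. In Section \ref{necessary} we prove that $\E$ is continuous, by a variant of Bonahon's intersection lemma \cite{Bo}.

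The converse is proved in Section \ref{strong}. If it failed, a connectedness argument would produce a bad sequence staying near $x$, so no extension of the Double Limit Theorem is needed. We rule out such a sequence by a cancellation argument modelled on Thurston's efficiency of pleated surfaces \cite{Th2}. Theorems \ref{local} and \ref{retract} are proved in Section \ref{contract}, and Theorem \ref{proper} in Section \ref{action}.

\section{Background material and definitions}\label{background}

Let $\Sigma$ be the union of the components of $\partial M$ that are not tori. We assume that $\Sigma\neq\emptyset$, since otherwise everything follows from Mostow--Prasad rigidity. We pass to subsequences without changing notation.

\subsection{Hyperbolic structures}

We give the space of complete hyperbolic metrics on ${\rm int}(M)$ the topology of smooth convergence on compact sets. Then $\SI(M)$ is its quotient by the diffeomorphisms isotopic to the identity.

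A hyperbolic $3$-manifold $N$ with finitely generated fundamental group is the interior of a compact manifold $\ol N$, by \cite{Ag2,CG}. A compact core $K\subset N$ is \emph{standard} if $N-{\rm int}(K)$ is a product $\partial K\times[0,\infty)$. For a standard core of ${\rm int}(M)$ we identify $\partial K$ with $\partial M$.

Representations $\rho_n$ converge \emph{strongly} to $\rho$ if they converge pointwise and their images converge to the image of $\rho$ in the Chabauty topology. Equivalently, every compact core of $N_\rho=\Hp^3/\rho(\pi_1(M))$ has embeddings into the $N_{\rho_n}$, for large $n$, which respect orientations and markings and under which the metrics converge smoothly.

The space $\SH(\pi_1(M))$ is separable and metrizable. Indeed, fix generators $g_i$ and normalize $\rho$ so that the function $\sum_i\cosh d(y,\rho(g_i)y)$ has its unique minimum at the origin. This exhibits $\SH(\pi_1(M))$ as the quotient of a separable metrizable space by ${\rm SO}(3)$.

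\subsection{Laminations and subsurface projections}

Let $Y\subset\Sigma$ be a connected essential subsurface, other than an annulus or a pair of pants. Its curve complex is Gromov hyperbolic \cite{MM}. The Gromov boundary is the space ${\cal EL}(Y)$ of minimal filling laminations, and curves $a_n$ converge to $L\in{\cal EL}(Y)$ if and only if all their projective limits are supported on $L$, see \cite{Kl}.

If a curve or lamination $c$ meets $Y$ essentially, its projection $\pi_Y(c)$ consists of the non-peripheral curves of $c$ in $Y$ and of those obtained by surgering an arc of $c\cap Y$ along $\partial Y$. Curves with bounded intersection number have projections at bounded distance. If $\pi_Y(c_n)\to L$, then every Hausdorff limit of components of $c_n\cap Y$ contains $L$.

A \emph{Bers decomposition} of a finite-area hyperbolic surface is a pants decomposition whose length is at most a fixed, sufficiently large constant depending only on $\Sigma$.

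\subsection{Gallimaufries}

A \emph{gallimaufry} $\Gamma=(P,m,L)$ consists of a multicurve $P\subset\Sigma$ and a structure on each component of $\Sigma-P$. We call these components the \emph{sides} of $\Gamma$. A \emph{moderate} side carries a complete hyperbolic metric of finite area, and an \emph{immoderate} side $Y$ carries a lamination $L_Y\in{\cal EL}(Y)$. We write $F$ for the union of the moderate sides, $m$ for the metric on $F$, and $L$ for the union of the $L_Y$. Points of the Teichm\"uller space $\T(\Sigma)$ are gallimaufries with $P=L=\emptyset$.

For a closed curve $c$, let $\ell_\Gamma(c)$ be $0$ if $c$ is homotopic into $P$, the $m$-length of $c$ if $c$ is otherwise homotopic into $F$, and $\infty$ in the remaining cases. Let $\pi_Y(\Gamma)=L_Y$ if $Y$ is an immoderate side. For any other $Y$, let $\pi_Y(\Gamma)$ be the projection of the union of $P$, $L$ and a Bers decomposition of $(F,m)$.

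We say that $\{\Gamma_n\}$ \emph{converges} to $\Gamma$ if:
\begin{enumerate}[i)]
\item $\ell_{\Gamma_n}(c)\to\ell_\Gamma(c)$ for every closed curve $c\subset F$, peripheral or not;
\item $\pi_Y(\Gamma_n)\to L_Y$ for every immoderate side $Y$ of $\Gamma$.
\end{enumerate}
Theorem \ref{main} shows in particular that, on admissible gallimaufries, this notion of convergence comes from a metrizable topology.

\begin{lemma}\label{teich}
Let $\Gamma$ be a gallimaufry.
\begin{enumerate}[(a)]
\item There is a sequence $\{m_j\}\subset\T(\Sigma)$ such that $\ell_{m_j}(c)\to\ell_\Gamma(c)$ for every closed curve $c$, and $\pi_Y(m_j)\to L_Y$ for every immoderate side $Y$. For every other $Y$, the projection $\pi_Y(m_j)$ is eventually at uniformly bounded distance from $\pi_Y(\Gamma)$.
\item There are sets $O_1\supset O_2\supset\cdots$ in $\T(\Sigma)$ such that $O_{j+1}$ is contractible in $O_j$, and such that a sequence in $\T(\Sigma)$ converges to $\Gamma$ if and only if it eventually lies in each $O_j$.
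\item A sequence in $\T(\Sigma)$ converges to at most one gallimaufry.
\end{enumerate}
\end{lemma}

\begin{proof}
For a multicurve $Q$, Fenchel--Nielsen coordinates split $\T(\Sigma)$ as $\T(\Sigma-Q)\times(\R_+\times\R)^Q$. Write $s^Q$ for the first coordinate of $s$. If the curves of $Q$ have $s$-length less than $1/2$, then $(\Sigma-Q,s)$ embeds into the cusped surface $s^Q$ with uniformly bounded dilatation \cite{BMMS}. Hence $\pi_Y(s)$ and $\pi_Y(s^Q)$ are uniformly close for every $Y\subset\Sigma-Q$.

(a) Take $Q=P$ and let the lengths of $P$ tend to $0$. Choose $m_j^P$ equal to $m$ on $F$, with Bers curves tending to $L_Z$ on each immoderate side $Z$. The assertion about lengths is then clear. If $Y$ meets $P$ essentially, or lies in $F$, some curve defining $\pi_Y(\Gamma)$ has bounded $m_j$-length. If $Y$ is a proper subsurface of an immoderate side $Z$, the Bers curves of $m_j$ eventually contain an arc parallel to an arc of $L_Z\cap Y$.

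(b) Let $Q\subset P$ consist of the curves adjacent to $F$, and let $Z=\Sigma-(Q\cup F)$. Define $O_j$ by three conditions on $s$: the lengths of $Q$ are less than $1/2j$; the surface $s^Q|_F$ is within Teichm\"uller distance $1/j$ of $m$; and, for each immoderate side $Y$, the Gromov product of $\pi_Y(s^Q)$ with $L_Y$ exceeds $R_j$. If $R_j\to\infty$, these sets characterize convergence to $\Gamma$.

Contract $O_{j+1}$ linearly in the lengths and twists of $Q$, radially towards $m$ in $\T(F)$, and along Teichm\"uller geodesics towards a point satisfying the third condition in $\T(Z)$. A Teichm\"uller geodesic projects to a uniform unparametrized quasi-geodesic in the curve complex of each subsurface \cite{Ra}. So the contraction stays in $O_j$ if $R_{j+1}-R_j$ is large enough.

(c) Suppose that $\{m_n\}$ converges to $\Gamma$ and to $\Gamma'$. A Hausdorff limit of Bers decompositions contains $L$ and $L'$, so these do not cross. A curve of bounded $m_n$-length meets the Bers curves a bounded number of times, so no curve in $F$ crosses $L'$. Each component of $L'$ therefore meets an immoderate side $Y$ of $\Gamma$ and equals $L_Y$. By symmetry $L=L'$. The remaining curves of $P$ and the metric $m$ are determined by the limits of the lengths.
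\end{proof}

\subsection{End invariants}

Let $x\in\SI(M)$ be represented by $N=({\rm int}(M),g)$. The rank one cusps of $N$ determine a multicurve $P\subset\Sigma$. Each component of $\Sigma-P$ faces either a geometrically finite end, which gives it a conformal structure, or a degenerate end, which gives it an ending lamination \cite{Bo,Ca1}. This defines the gallimaufry $\E(x)$.

Call a gallimaufry \emph{admissible} if $P$ and the boundary tori make $M$ a pared manifold, if each $L_Y$ supports a measured lamination in the Masur domain of $Y$, and if, when the pared manifold is an $I$-bundle and $F=\emptyset$, the lamination $L$ is not the lift of a lamination of the base. We use the following known results.

\begin{enumerate}[(K1)]
\item If $\E(x)=\E(x')$, then $x$ and $x'$ have conjugate holonomies. This is the Ending Lamination Theorem \cite{Mi,BCM}. A proof covering compressible ends is given in \cite{Bow1}.
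\item The image of $\E$ is the set of admissible gallimaufries \cite{NS,Oh}.
\item The map $\E$ restricts to a homeomorphism $\MP(M)\to\T(\Sigma)$. This is Ahlfors--Bers theory, see \cite[Chapter 7]{CMc}.
\item Geometrically finite, minimally parabolic representations are dense in $\SH(\pi_1(M))$. This is the strong form of the Density Theorem \cite{NS,Oh}, followed by the opening of rank one cusps \cite{Ab,Du}.
\item If $Y$ faces a degenerate end, there are simple closed curves $e_k\subset Y$ converging to $L_Y$ which are homotopic, within that end, to closed geodesics $e_k^*$ of bounded length that leave every compact set \cite{Ca1,Ca2}.
\item Limit sets converge in the Hausdorff topology under strong convergence \cite{Bow2}. Conversely, an algebraically convergent sequence converges strongly if its limit has empty domain of discontinuity \cite{Ca2}, or if that domain is non-empty and the limit sets converge \cite{JM}.
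\end{enumerate}

For $z\in\MP(M)$, let $\Sigma_D$ be the surface at distance $D$ from the convex core. Normal geodesics identify it with the conformal boundary.

\begin{lemma}\label{top}
A simple closed curve of length at most $B$ in the conformal boundary is homotopic to a curve on $\Sigma_D$ whose length is bounded in terms of $B$ and $D$.
\end{lemma}

\begin{proof}
The identification is $\cosh D$-Lipschitz from the Thurston metric to $\Sigma_D$. At a point of the domain of discontinuity where the Poincar\'e metric has injectivity radius $r$, the Thurston metric is at most $C(1+1/r)$ times the Poincar\'e metric, with $C$ universal \cite[\S3]{BC}. By the Collar Lemma, $r\geq\min\{\eps(B),\ell/2\}$ along a simple closed geodesic of length $\ell\leq B$. Its Thurston length is therefore bounded.
\end{proof}

\section{Making the boundary incompressible}\label{drilling}

From here to the end of Section \ref{strong} we fix $x\in\SI(M)$, represented by $N=({\rm int}(M),g)$, with $\E(x)=\Gamma=(P,m,L)$. The letter $C$ denotes constants, not always the same, that depend on $x$ and on choices made for $x$, but not on the index of a sequence.

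\subsection{A link with acylindrical complement}

\begin{lemma}\label{words}
There is a finite set ${\cal R}\subset\pi_1(M)$ of elements that are loxodromic in $N$, such that:
\begin{enumerate}[(a)]
\item no element of ${\cal R}$ is conjugate to a power of a simple closed curve on $\partial M$;
\item if $\pi_1(M)$ acts on a simplicial tree and every element of ${\cal R}$ is elliptic, then there is a global fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let ${\cal R}_0$ consist of the non-trivial elements among a finite set of generators and their pairwise products. By Serre's lemma \cite[I.6.5]{Se}, ${\cal R}_0$ satisfies (b). For $t\in{\cal R}_0$, ping-pong provides a power $v$ of $t$ and an element $u$ which freely generate a group $H$, in which every element not conjugate into $\langle v\rangle$ is loxodromic. Put the two elements
$$w_\pm=uv^2u^{-1}v^{\pm3}$$
in ${\cal R}$. If $t$ is hyperbolic on a tree, so are $uv^2u^{-1}$ and $v^3$, and hence so is one of $w_+$, $w_-$, see \cite[\S1]{CuM}. This proves (b).

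Suppose that $w=w_\pm$ is conjugate to a power of a simple closed curve on $\partial M$. Since $w$ is not a proper power in $H$, it is then represented by a simple closed curve on the boundary of the cover of $M$ associated to $H$. Attaching a $2$-handle gives an orientable $3$-manifold with fundamental group $\langle u,v\mid uv^2u^{-1}=v^{\mp3}\rangle$. This is impossible, because in a $3$-manifold group the $p$-th and $q$-th powers of an element of infinite order can be conjugate only if $|p|=|q|$, see \cite[Chapter VI]{JS}.
\end{proof}

Consider the primitive closed geodesics of $N$ that carry the elements of ${\cal R}$. At each multiple point, displace the strands by small generic isometries, cut off away from that point. After the corresponding $C^2$-small change of metric we have a geodesic link $\gamma$ with a hyperbolic neighborhood, as in \cite[\S5]{Ca1}. Replace a small tube about $\gamma$ by a negatively curved cusp, as in \cite{Ag1}. The result is a complete metric $h$ of pinched negative curvature on $X=N-\gamma$.

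Fix a standard core $K$ whose interior contains $\gamma$ and the closure of the set where $h\neq g$. Let $K^\gamma$ be the complement in $K$ of a small open tube about $\gamma$.

\begin{lemma}\label{acyl}
Let $M'$ be a compact, orientable, irreducible manifold homotopy equivalent to $M$, and let $\gamma'\subset{\rm int}(M')$ be a link homotopic to $\gamma$. Then $\partial M'$ is incompressible in $M'-\gamma'$. Moreover $K^\gamma$, with its boundary tori removed, has a finite-volume hyperbolic metric with totally geodesic boundary.
\end{lemma}

\begin{proof}
Let $A$ be a compressing disc for $\partial M'$ in $M'-\gamma'$ or, when $(M',\gamma')=(K,\gamma)$, an incompressible annulus in $K^\gamma$ with boundary in $\Sigma$. The elements of ${\cal R}$ are elliptic in the tree dual to the preimage of $A$ in the universal cover of $M'$, so there is a global fixed point. Hence $A$ separates $M'$, and one of the two parts, say $V$, has the same image in $\pi_1(M)$ as $A$. By Lemma \ref{words}(a), $V$ contains no component of the link. If $A$ is a disc, then $V$ is simply connected and $\partial A$ is inessential, a contradiction.

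Let $A$ be an annulus. If its core is non-trivial in $\pi_1(M)$, then $V$ is a solid torus in which $A$ is longitudinal, so $A$ is boundary parallel. Otherwise $V$ lifts to the universal cover $\wt K$, whose boundary is planar. So $V\cap\partial K$ is an annulus $A'$ and $\partial V$ is a torus. Negative curvature makes $K^\gamma$ irreducible and atoroidal, so $V$ is a solid torus. Attaching a $2$-handle to $\wt K$ along $A'$ gives a simply connected manifold, in which the union of $V$ and the handle is bounded by a sphere. Thus the core of $A'$ generates $\pi_1(V)$, and again $A$ is boundary parallel.

An incompressible annulus from $\Sigma$ to a boundary torus would give an essential annulus with boundary in $\Sigma$, namely the frontier of a neighborhood of its union with the torus. Negative curvature excludes essential annuli between tori. So $K^\gamma$ is acylindrical, and Thurston's hyperbolization theorem \cite{Th1} applies.
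\end{proof}

In particular, distinct boundary components of the universal cover of $K^\gamma$ have stabilizers that intersect trivially.

\subsection{Nearby manifolds}

Let $K_1\supset K$ be a standard core of $N$. An \emph{$\eta$-copy} of $K_1$ in a hyperbolic manifold $(N',g')$ is an orientation-preserving embedding $\psi:K_1\to N'$ which is a homotopy equivalence, and for which $\psi^*g'$ is $\eta$-close to $g$ in the $C^2$ norm. We identify $K_1$ with its image.

Give $X'=N'-\gamma$ the metric equal to $g'$ outside $K$ and to $h+\chi\cdot(g'-g)$ on $K-\gamma$. Here $\chi$ is a fixed cut-off function, equal to $1$ near $\partial K$ and supported where $h=g$. For small $\eta$, the curvature of $X'$ is pinched between fixed negative constants and $K^\gamma$ lies in a fixed thick part. We only consider such $\eta$. For a sequence $\{N_n\}$ we write $X_n$.

Let $S$ be a component of $\Sigma=\partial_{\chi<0}K$, and let $W$ be the closure of the adjacent component of $N'-K$. The boundary of a compact core is incompressible in the closure of its complement. By Lemma \ref{acyl}, $G=\pi_1(S)$ therefore injects into $\pi_1(X')$. Let $\wt S\subset\wt W\subset\wt X'$ be the lifts preserved by $G$. We fix a reference hyperbolic metric on $S$, with length function $\ell_0$.

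\begin{lemma}\label{undistorted}
For $y,y'\in\wt S$ we have $d_{\wt W}(y,y')\leq C\,d_{\wt X'}(y,y')+C$, where $d_{\wt W}$ is the path metric of $\wt W$.
\end{lemma}

\begin{proof}
The lift of $K^\gamma$ adjacent to $\wt S$ is uniformly bilipschitz to a convex subset of $\Hp^3$, bounded by planes, with horoballs removed. The nearest point projection to the plane $\wt S$ is Lipschitz. It sends every other boundary component to a set of bounded diameter, and distinct boundary components are a definite distance apart.

A path from $y$ to $y'$ consists of arcs in $\wt W$, arcs in this lift of $K^\gamma$, and excursions that leave and return through one of the other boundary components. Merge consecutive excursions through the same component. Then project the arcs of the second kind to $\wt S$, and replace each excursion by a bounded path in $\wt S$.
\end{proof}

Say that $y\in\wt X'$ is \emph{$\eps$-thin} if some non-trivial element of $G$ moves it less than $\eps$, and \emph{$\eps$-thick} otherwise. Fix a Margulis constant $\eps_0$ for our curvature bounds.

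\begin{lemma}\label{packing}
Let $D>0$ and $\eps>0$.
\begin{enumerate}[(a)]
\item The number of elements of $G$ that move an $\eps$-thick point by at most $D$ is bounded in terms of $D$ and $\eps$.
\item The $D$-neighborhood of an $\eps'$-thin point is $\eps$-thin, if $\eps'$ is small enough in terms of $D$ and $\eps$.
\item The elements of $G$ that move a given point by at most $D$ lie in a bounded number of maximal cyclic subgroups. They lie in a single one if the point is $\eps'$-thin, with $\eps'$ small in terms of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is volume comparison. At least $1/\eps'$ elements move an $\eps'$-thin point by at most $1$, and they move the points of its $D$-neighborhood by at most $2D+1$. So (a) implies (b). If the $D$-neighborhood of $y$ is $\eps_0$-thin, an element moving $y$ by at most $D$ preserves a component of the $\eps_0$-thin part, and this component has cyclic stabilizer. So (a) and (b) imply (c).
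\end{proof}

\subsection{Straight surfaces}\label{straight}

Let $Z$ be a compact connected surface with $\chi(Z)\leq0$. Triangulate it with one vertex on each boundary component and no other vertex, or with a single vertex if $Z$ is closed. A $\pi_1$-injective map $f:Z\to X'$ is \emph{straight} if its edges are geodesic and its triangles are geodesic cones. If $Z$ is closed, we also require that one edge be mapped to a closed geodesic.

These are the simplicial surfaces of \cite{Bo,Ca1}. The induced metric on $Z$ is locally ${\rm CAT}(0)$, its area is bounded in terms of $\chi(Z)$, and $f$ is $1$-Lipschitz. To avoid degenerate triangles one adds a small multiple of the flat metric in which each triangle is equilateral. The triangles then become ruled surfaces in $\wt X'\times\R^2$, and the three properties persist.

\begin{lemma}\label{surfaces}
Let $f:Z\to X'$ be straight, with boundary of bounded length, and let $\eps>0$. There are $B$ and $R$, depending only on $\eps$, $\chi(Z)$ and the bounds on length and curvature, such that:
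\begin{enumerate}[(a)]
\item there are $B$ points of $Z$ such that every point of $Z$ either is within $\eps$ of one of them or lies on an essential loop shorter than $\eps$;
\item if $y$ lies on no essential loop shorter than $\eps$ and $d(y,\partial Z)>R$, then there are two non-commuting loops of length at most $R$ based at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Boundedly many $\eps$-balls cover the $\eps/2$-neighborhood of $\partial Z$. Any other point that lies on no essential loop shorter than $\eps$ is the centre of an embedded $\eps/2$-disc, of area at least $\pi\eps^2/4$. A maximal $\eps$-separated set of such points has bounded size, which gives (a).

If the loops of length at most $R$ at $y$ generate a cyclic group $H$, the $R/2$-ball about $y$ in $\wt Z/H$ embeds in $Z$. Along a geodesic from $y$ running directly away from an axis of $H$, the displacement of each element of $H$ is non-decreasing. So this ball contains a number of disjoint embedded $\eps/2$-discs that grows linearly in $R$. The area bound gives (b).
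\end{proof}

We now describe the straight surfaces used in Sections \ref{necessary} and \ref{strong}. Realize an immoderate side $Y\subset S$ of $\Gamma$ as a component of the complement of a thin neighborhood of the geodesic multicurve $P$. Fix a vertex on each component of $\partial Y$. The \emph{pieces} of $S$ are $Y$ and the components of the closure of $S-Y$, some of which may be annuli.

Let $c$ be a simple closed curve that crosses $\partial Y$ essentially. Pushing all twisting out of $Y$, we may assume that $c\cap Y$ consists of arcs $\alpha_1,\dots,\alpha_r$ that are, up to a tiny perturbation, geodesic and orthogonal to $\partial Y$. Slide their endpoints along $\partial Y$, by less than a full turn, to the vertices. Then $c$ becomes a closed edge path
$$a_1b_1\cdots a_rb_r$$
in a triangulation of $S$ that contains $\partial Y$ and has no other vertices. The edge $a_i$ corresponds to $\alpha_i$, and $b_i$ lies in a piece other than $Y$.

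Let $f_c:S\to X'$ be the straightening of the inclusion, with the vertices fixed. Lemma \ref{surfaces} applies to its restriction to each piece, with constants independent of $c$.

\section{Cores are unknotted}\label{cores}

When $\partial M$ is compressible, a compact core may be knotted. We show that this does not happen to a sufficiently good copy of a sufficiently large core.

\begin{proposition}\label{unknot}
There are a standard core $K_1\supset K$ and $\eta>0$ such that every $\eta$-copy of $K_1$ in a hyperbolic manifold is standard.
\end{proposition}

It suffices to consider manifolds $N_n$ containing $\eta_n$-copies of an exhausting sequence of standard cores, with $\eta_n\to0$, and to show that $K$ is standard in $N_n$ for large $n$. Note that $X_n$ converges geometrically to $X$.

Let $\ol W$ be a component of $\ol N_n-{\rm int}(K)$. Since $K$ is a core, $S=\ol W\cap K$ is connected; for the moment it may be a torus. Let $S'=\ol W\cap\partial\ol N_n$. Call an embedded annulus in $\ol W$ \emph{vertical} if it joins $S$ to $S'$ and its core is non-trivial in $\pi_1(M)$.

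\begin{claim}\label{cobordism}
Cut $\ol W$ along disjoint vertical annuli, and let $V$ be a resulting component. Then $Z=V\cap S$ and $Z'=V\cap S'$ are connected and have the same Euler characteristic. If $Z$ or $Z'$ is $\pi_1$-injective in $\ol N_n$, then $V$ is a product $Z\times[0,1]$.
\end{claim}

\begin{proof}
Take coefficients in $\Z[\pi_1(M)]$. Since $K$ is a core, excision gives $H_*(\ol W,S)=0$. The Mayer--Vietoris sequence gives $H_*(V,Z)=0$, and Poincar\'e--Lefschetz duality gives $H_*(V,Z')=0$. The same then holds with integer coefficients, which proves the first assertion.

It also follows that the preimages of $Z$ and $Z'$ in the universal cover of $\ol N_n$ have the same first homology. So one of these surfaces is $\pi_1$-injective in $\ol N_n$ if and only if the other is. In that case the frontier of $V$, which deformation retracts to $Z$, is $\pi_1$-injective, and hence so is $V$. The vanishing of $H_0(V,Z)$ shows that $\pi_1(Z)$ and $\pi_1(V)$ have the same image. Thus $\pi_1(Z)\to\pi_1(V)$ is an isomorphism, and $V$ is a product by \cite[Theorem 10.2]{He}.
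\end{proof}

This disposes of tori, so let $S\subset\Sigma$. Choose a maximal family ${\cal A}$ of disjoint vertical annuli whose boundary curves on $S$ are isotopic to components of $P$, and whose boundary curves on $S'$ are pairwise non-parallel. Let $V$, $Z$, $Z'$ be as above for this family. Then $\chi(Z')<0$. We must show that $V$ is a product, and we may assume that $Z'$ is compressible in $\ol N_n$. By Lemma \ref{acyl}, $Z'$ is $\pi_1$-injective in $X_n$.

\begin{claim}\label{tree}
\begin{enumerate}[(a)]
\item No essential, non-peripheral simple closed curve of $Z'$ is homotopic in $X_n$ into a curve of $P$ or into a boundary torus of $K^\gamma$.
\item If $\pi_1(Z')$ is conjugate in $\pi_1(X_n)$ into $\pi_1(K^\gamma)$, then $V$ is a product.
\end{enumerate}
\end{claim}

\begin{proof}
Consider the Bass--Serre tree of $X_n$ cut along $\partial K^\gamma$. No non-trivial element fixes two edges at a vertex corresponding to $K^\gamma$. So the fixed set of a non-trivial element of $\pi_1(\ol W)$ lies in the star of the vertex corresponding to $\ol W$. In (a), an offending curve $q$ is therefore homotopic in $\ol W$ to a power of a curve of $P\cap S$. In (b), $Z'$ is homotopic in $\ol W$ into $S$.

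These homotopies can be taken in $V$. Indeed, in the universal cover of $\ol W$, the group $\langle q\rangle$ or $\pi_1(Z')$ preserves a lift $\wt V$ of $V$ and a lift of the target. If the two lifts are disjoint, the group also preserves the lift of an annulus of ${\cal A}$ that is adjacent to $\wt V$ and separates them. This is impossible for $\pi_1(Z')$. For $q$, it gives a homotopy in $V$ to a power of a boundary curve of $Z$, which is again isotopic to a curve of $P$.

Now apply the enclosing property of the characteristic submanifold \cite{JS,Jo}. In (a), it yields an embedded vertical annulus in $V$ from $q$ to a curve isotopic to a component of $P$. This contradicts the maximality of ${\cal A}$. In (b), it yields an embedded product $Z'\times[0,1]\subset V$ joining $Z'$ to a subsurface of $Z$. Since $\chi(Z)=\chi(Z')$, the rest of $Z$ consists of annuli, whose cores are homotopic to boundary curves of $Z'$ and hence are non-trivial in $\pi_1(M)$. By Claim \ref{cobordism}, the remaining components of $V$ are products as well.
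\end{proof}

\begin{proof}[Proof of Proposition \ref{unknot}]
We verify the hypothesis of Claim \ref{tree}(b). In this proof, thin parts refer to the whole group $\pi_1(X_n)$. Choose $\eps$ so that $K^\gamma$ is $\eps$-thick, and let $R$ be given by Lemma \ref{surfaces}(b). Choose $\eps'$ so small that the cusps of the $\eps'$-thin part of $X$ are at distance more than $R+1$ from $K^\gamma$. For large $n$, let $T_n$ be the union of the corresponding components of the $\eps'$-thin part of $X_n$. They are cusps or Margulis tubes, and they have the same fundamental groups as the cusps of $X$.

Let $\mu\subset Z'$ be an essential simple closed curve that is null-homotopic in $\ol N_n$. We construct a straight map $f:Z'\to X_n$, homotopic to the inclusion, with $\mu$ represented by an edge. If $Z'$ has boundary, join $\mu$ to a boundary vertex by an arc, and map the boundary curves to short loops inside $T_n$. This is possible because they are homotopic to curves of $P$. If $Z'$ is closed, map $\mu$ to its closed geodesic. This geodesic exists, for otherwise $\mu$ would be homotopic into a cusp of $N_n$, where it would be non-trivial, or into a cusp of $\gamma$, contrary to Claim \ref{tree}(a).

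A geodesic loop of $X_n$ that avoids $K$ is a geodesic loop of $N_n$, and so is not null-homotopic in $N_n$. Hence $f(Z')$ meets $K$. It does not lie in a cusp of $\gamma$, so there is $y\in Z'$ with $f(y)\in K^\gamma$.

Perturb $T_n$ so that its boundary is transverse to $f$, and let $Z_0$ be the component of $Z'-f^{-1}({\rm int}(T_n))$ containing $y$. By Lemma \ref{surfaces}(b), $Z_0$ contains two loops that do not commute in $\pi_1(Z')$. By Claim \ref{tree}(a), its boundary curves are inessential or peripheral in $Z'$. So $\pi_1(Z_0)\to\pi_1(Z')$ is onto.

By Lemma \ref{surfaces}(a), the connected set $f(Z_0)$ is covered by a bounded number $B$ of $\eps'$-balls and by components of the $\eps'$-thin part other than those of $T_n$. Define compact sets in $X$ by $Q_0=K^\gamma$, and by letting $Q_{j+1}$ be the closed $1$-neighborhood of the union of $Q_j$ and the $2\eps'$-Margulis tubes that meet it. To pass from one thin component to another, $f(Z_0)$ must cross one of the balls. Hence $f(Z_0)$ lies in the copy of $Q_{2B+2}$ when $n$ is large. That set is independent of $n$, so it lies in $K'-\gamma$ for a fixed standard core $K'\supset K$. Since $K'-\gamma$ deformation retracts to $K^\gamma$, the group $\pi_1(Z')$ is conjugate into $\pi_1(K^\gamma)$.

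Thus every $V$ is a product, and so is $\ol W$.
\end{proof}

\begin{corollary}\label{covering}
The set $\SH(M)$ is open and closed in $\SH(\pi_1(M))$, and $\SI(M)\to\SH(M)$ is a regular covering with group $\Mod_0(M)$. The space $\SI(M)$ is separable and metrizable, and $\MP(M)$ is dense in it.
\end{corollary}

\begin{proof}
The projection is continuous, and its fibres are the orbits of $\Mod_0(M)$. If $\{\rho_n\}$ converges strongly to the holonomy of $x$, then by Proposition \ref{unknot} the approximate isometries extend to diffeomorphisms ${\rm int}(M)\to N_{\rho_n}$. So the $\rho_n$ lift to a sequence converging to $x$. Hence the projection is open and $\SH(M)$ is open. The sets $\SH(M')$ partition $\SH(\pi_1(M))$, so $\SH(M)$ is also closed.

Suppose that metrics $g_n$ and $g_n'$ both converge to $g$, and that there are isometries $\phi_n$ from $g_n$ to $g_n'$ homotopic to the identity. The generators of $\pi_1(M)$ have bounded displacement at a base point and at its image, so $\phi_n$ moves the base point a bounded distance. Every limit of $\{\phi_n\}$ is an isometry of $g$ homotopic to the identity, hence is the identity. So for large $n$, $\phi_n$ is isotopic to a diffeomorphism that is the identity on $K$, and therefore to the identity. The projection is thus locally injective, and it is a covering. The last sentence follows from this and (K4).
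\end{proof}

\section{Necessary conditions}\label{necessary}

\begin{proposition}\label{continuous}
If $\{z_n\}\subset\MP(M)$ converges to $x$, then $m_n=\E(z_n)$ converges to $\Gamma$.
\end{proposition}

Represent $z_n$ by $N_n=({\rm int}(M),g_n)$, with $g_n\to g$. The core $K$ stays at bounded distance from the convex cores. So we can fix $D\geq4$ such that $K$ lies within distance $D-1$ of the convex core, in $N$ and in every $N_n$. The proposition is the conjunction of Lemmas \ref{moderate} and \ref{immoderate}.

\subsection{Moderate sides}

\begin{lemma}\label{moderate}
For every closed curve $c\subset F$ we have $\ell_{m_n}(c)\to\ell_\Gamma(c)$.
\end{lemma}

\begin{proof}
Represent $c$ by a loop of length less than $\ell_\Gamma(c)+\delta$ in the conformal boundary of $N$. Push it along normal geodesics to distance $D$ from the convex core. By (K6) the limit sets converge, and hence so do their convex hulls. For large $n$, the outward normal rays of $N_n$ issuing from the pushed loop therefore avoid $K$. They end on a loop that represents $c$ in the conformal boundary of $N_n$, and a lift of this loop is uniformly close to a lift of the original one.

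The Poincar\'e metrics converge on compact subsets of the domain of discontinuity of $N$, see \cite{Hej}. Hence $\limsup\ell_{m_n}(c)\leq\ell_\Gamma(c)$. In particular the lengths of the peripheral curves of $F$ tend to $0$. Every subsequence of $\{m_n|_F\}$ thus has a limit which is a finite-area metric, and in which no curve is longer than in $m$. Such a metric equals $m$, by \cite[Theorem 3.1]{Th3}.
\end{proof}

\subsection{Immoderate sides}

Let $Y\subset S$ be an immoderate side. We work in the cover $X_n^S=\wt X_n/G$, to which $W=S\times[0,\infty)$ lifts homeomorphically.

Suppose that $f_0,f_1:S\to X_n^S$ are homotopic to the inclusion and avoid a connected set. A homotopy from $f_0$ to $f_1$ has a degree over that set. Since $H_3(X_n^S)=0$, the degree depends only on $f_0$ and $f_1$, and it is additive under concatenation. We say that the set \emph{separates} $f_0$ from $f_1$ if the degree is non-zero.

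\begin{lemma}\label{linking}
Let $e\subset S$ be a simple closed curve whose geodesic $e^*\subset X_n^S$ has length at most $B$ and has its $3$-neighborhood in $W$. Suppose that $f_0$ and $f_1$ avoid the $2$-neighborhood of $e^*$, and that $e^*$ separates them. Let $c\subset S$ be a simple closed curve such that $f_j(c)$ is homotopic, within distance $1$ of $f_j(S)$, to a broken geodesic with $k_j$ segments. Then
$$i(e,c)\leq C(k_0+k_1),$$
where $C$ depends on $B$ but not on $e$ or $c$.
\end{lemma}

\begin{proof}
Let $H:S\times[0,1]\to X_n^S$ be a homotopy from $f_0$ to $f_1$, of degree $d\neq0$ over $e^*$. Lift it to the cyclic covers associated to $e$, and make the lift transverse to the closed geodesic. The preimage of that geodesic is a closed $1$-manifold, homologous to $d$ times the core of the annular cover of $S$. Consequently, if a lift $\wt c$ of $c$ crosses a lift $\wt e$ of $e$, the strip $H(\wt c\times[0,1])$ has algebraic intersection number $\pm d$ with the axis $\wt e^{\,*}$.

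Replace the annulus $H(c\times[0,1])$ by one made of $k_0+k_1$ geodesic triangles and bounded by the two broken geodesics. This does not change the intersection numbers, and the new annulus has area at most $C(k_0+k_1)$.

The $1$-neighborhood of $\wt e^{\,*}$ is a tube of constant curvature $-1$, and Fermi coordinates give a $1$-Lipschitz map from it onto a hyperbolic disc of radius $1$. The lifted strip meets this tube in a bounded set, because the elements preserving $\wt c$ and $\wt e$ have no common power. It maps to the disc with degree $\pm d$. So the strip has area at least $\pi$ inside the tube.

The lifts $\wt e$ crossing $\wt c$ form $i(e,c)$ orbits under the stabilizer of $\wt c$. By Lemma \ref{packing}(c), each point lies in a bounded number of the tubes. Adding up the areas gives the inequality.
\end{proof}

\begin{lemma}\label{immoderate}
We have $\pi_Y(m_n)\to L_Y$.
\end{lemma}

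\begin{proof}
Let $c_n$ be a Bers curve of $m_n$ that meets $Y$ essentially, and let $e_k$ be distinct curves as in (K5). For each large $k$, and for all $n$ large in terms of $k$, the geodesic $e_k^*$ of $X_n^S$ has length at most a fixed $B$ and has its $3$-neighborhood in $W$. It is then a closed geodesic of $N_n$, so it lies in the convex core. Hence it separates the inclusion $f_-:S\to\partial W$ from the inclusion $f_+$ of the component of $\Sigma_D$ lying in $W$. By Lemma \ref{top}, we may assume that $f_+(c_n)$ has bounded length.

We claim that there is $C_1$ with the following property. For every large $k_0$ and all $n$ large in terms of $k_0$, there are $k\in[k_0,k_0+C_1]$ and $d_n\in\pi_Y(c_n)$ such that
\begin{equation}\label{ineq}
i(e_k,d_n)\leq C\,\ell_0(d_n).
\end{equation}
If $c_n\subset Y$, take $d_n=c_n$ and apply Lemma \ref{linking} to $f_-$ and $f_+$. Otherwise, consider the map $f=f_{c_n}$ of Section \ref{straight}, and the arcs $\alpha_1,\dots,\alpha_r$ of $c_n\cap Y$.

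We first check that $f(S)$ meets the $2$-neighborhood of $e_k^*$ for at most $C_1$ of the indices under consideration. Fix $\eps$ small in terms of $B$, as in Lemma \ref{packing}(c), and such that $\wt S$ is $\eps$-thick. Mark the points given by Lemma \ref{surfaces}(a) on all the pieces. Suppose that a point $y$ of the lifted surface is within $2$ of the axis of a conjugate $t$ of $e_k$, so that $t$ moves $y$ by at most $B+4$. If $y$ is $\eps$-thick, it is within $\eps$ of a lift of a marked point. If not, $t$ generates the stabilizer of the thin component containing $y$. The lifted surface meets the frontier of that component, and does so within $\eps$ of a lift of a marked point. In both cases a non-trivial power of $t$ moves a lift of a marked point a bounded distance. Lemma \ref{packing}(c) then bounds the number of indices.

Choose $k\in[k_0,k_0+C_1]$ such that $f$ avoids the $2$-neighborhood of $e_k^*$. By additivity of the degree, $e_k^*$ separates $f$ from $f_-$ or from $f_+$.

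In the first case, let $d_n$ be a non-peripheral curve obtained by surgery on $\alpha_1$. It is an edge path with at most four edges. Lemma \ref{linking} gives $i(e_k,d_n)\leq C(\ell_0(d_n)+4)$, which implies (\ref{ineq}).

In the second case, Lemma \ref{linking} gives $\sum_i i(e_k,\alpha_i)=i(e_k,c_n)\leq C(2r+C)$. So some $\alpha_i$ meets $e_k$ a bounded number of times. A curve $d_n$ obtained by surgery on this arc also meets $e_k$ a bounded number of times, and (\ref{ineq}) holds again.

Now let $k_0$ tend to infinity slowly with $n$. We obtain $k_n\to\infty$ such that
$$\frac{i(e_{k_n},d_n)}{\ell_0(e_{k_n})\,\ell_0(d_n)}\leq\frac{C}{\ell_0(e_{k_n})}\longrightarrow0.$$
Every projective limit of $\{d_n\}$ therefore has zero intersection with a measure on $L_Y$, and so is supported on $L_Y$. Hence $\pi_Y(m_n)\to L_Y$.
\end{proof}

\section{Strong convergence}\label{strong}

We prove the converse first for sequences that are known to stay near $x$. Let $K_1$ and $\eta$ be given by Proposition \ref{unknot}, and let $K_2$ be a standard core containing $K_1$ in its interior. Let ${\cal U}\subset\SI(M)$ be the set of points represented by a metric that is $\eta/2$-close to $g$ in the $C^3$ norm on $K_2$. This is a neighborhood of $x$.

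\begin{proposition}\label{nearby}
Let $\{z_n\}\subset{\cal U}\cap\MP(M)$, and suppose that $m_n=\E(z_n)$ converges to $\Gamma$. Then the holonomies $\rho_n$ of the $z_n$ have a strongly convergent subsequence.
\end{proposition}

\subsection{The algebraic limit}

Let $N_n$ represent $z_n$. After normalization, the developing maps have uniformly bounded derivatives up to order four over $K_2$. So a subsequence converges, and the $\rho_n$ converge algebraically to a discrete faithful representation $\rho_\infty$, with quotient $N_\infty$.

The limit of the developing maps descends to a local diffeomorphism from ${\rm int}(K_2)$ to $N_\infty$. It is injective, since two points with the same image would force a failure of injectivity in $N_n$ for large $n$. After smoothing, we obtain an $\eta$-copy of $K_1$ in $N_\infty$. By Proposition \ref{unknot} this copy is standard. So the end invariants of $N_\infty$ form a gallimaufry $\Gamma_\infty=(P_\infty,m_\infty,L_\infty)$ on $\Sigma$. For a component $S$ of $\Sigma$, write $W_n\subset N_n$ and $W_\infty\subset N_\infty$ for the adjacent product regions.

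\subsection{Degenerate ends of the limit}

For a simple closed geodesic $a\subset S$ and for $y,y'\in\wt S$, let $\nu_a(y,y')$ be the number of lifts of $a$ that separate $y$ from $y'$.

\begin{lemma}\label{wall}
Let $Y\subset S$ be an immoderate side of $\Gamma$ that is not contained in an immoderate side of $\Gamma_\infty$. Then there is a simple closed geodesic $a\subset S$ crossing $L_Y$ such that, for all $y,y'\in\wt S$,
$$\liminf_{n\to\infty}d_{\wt X_n}(y,y')\geq C^{-1}\nu_a(y,y')-C.$$
\end{lemma}

\begin{proof}
Either $L_Y$ crosses a curve $a$ of $P_\infty$, or $Y$ lies in a moderate side of $\Gamma_\infty$. In the second case let $a$ be any non-peripheral simple closed curve in $Y$.

In both cases there is a properly embedded annulus $a\times[0,\infty)\subset W_\infty$ whose lifts to $\wt W_\infty$ are a definite distance $\delta$ apart. In the first case, take it to be eventually a totally geodesic annulus in the cusp. In the second, take it to be eventually a union of rays normal to the convex core, and use the fact that the retraction to an equidistant surface is $1$-Lipschitz. A path from $y$ to $y'$ in $\wt W_\infty$ crosses $\nu_a(y,y')$ of these lifts. Hence
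$$d_{\wt W_\infty}(y,y')\geq\delta(\nu_a(y,y')-1).$$
By Lemma \ref{undistorted}, it remains to show that $d_{\wt W_\infty}(y,y')\leq\liminf d_{\wt W_n}(y,y')$.

Let $\sigma_n$ be paths of bounded length from $y$ to $y'$ in $\wt W_n$, and let $\sigma_0$ be a fixed path from $y$ to $y'$ in $\wt S$. The loop $\sigma_n\sigma_0^{-1}$ bounds a geodesic cone in $\wt X_n$, with bounded Lipschitz constant. Its projection to $N_n$ stays a definite distance from $\gamma$. Develop these discs into $\Hp^3$ and pass to a limit.

Each lift of $K$ or of $\gamma$ from $N_\infty$ to $\Hp^3$ is a limit of lifts from $N_n$. So the limit disc projects into $N_\infty-\gamma$, and the limit $\sigma$ of the $\sigma_n$ projects into $W_\infty$. Since $\pi_1(W_\infty)=G$ injects into $\pi_1(N_\infty-\gamma)$, the path $\sigma$ is homotopic to $\sigma_0$ in $W_\infty$. Its length is at most the lower limit of the lengths of the $\sigma_n$.
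\end{proof}

We need the following lemma of Ol'shanskii \cite[Lemma 25]{Ol}, in the form stated in \cite[\S3]{Os}.

\begin{lemma}\label{polygon}
Given $\delta$, there are $c_1$ and $c_2$ with the following property. Divide the sides of a geodesic $k$-gon in a $\delta$-hyperbolic space into three classes, with total lengths $s_1,s_2,s_3$. Suppose that $s_1>\xi k$ and $s_3<10^{-3}\xi k$ for some $\xi\geq c_2$. Then a side of the first class and a different side of the first or second class contain segments of length at least $10^{-3}\xi$ whose corresponding endpoints are within $c_1$ of each other.
\end{lemma}

\begin{lemma}\label{degenerate}
Every immoderate side of $\Gamma$ is contained in an immoderate side of $\Gamma_\infty$.
\end{lemma}

\begin{proof}
Suppose that $Y\subset S$ is a counterexample, and let $a$ be given by Lemma \ref{wall}. Let $c_n$ be a Bers curve of $m_n$ that meets $Y$ essentially. For a fixed large $D$, the surface $\Sigma_D\subset N_n$ lies outside $K$. So by Lemma \ref{top}, $c_n$ has bounded translation length in $\wt X_n$.

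Realize the components of $c_n\cap Y$ as closed geodesics or orthogonal geodesic arcs in the reference metric. Since $\pi_Y(c_n)\to L_Y$, their minimal length tends to infinity, and none of their Hausdorff limits crosses $L_Y$. Being simple, they enter a fixed collar of $\partial Y$ only along their perpendicular end segments. A complete geodesic in $Y$ that avoids this collar and does not cross $L_Y$ accumulates on $L_Y$, and so crosses $a$. By compactness there is $T_0$ such that, for large $n$, every segment of length $T_0$ in a component of $c_n\cap Y$ crosses $a$.

The inclusions $\wt S\to\wt X_n$ are equivariant and uniformly Lipschitz. So the estimate of Lemma \ref{wall} holds, for large $n$, uniformly over the pairs at any given bounded distance in $\wt S$. The lifts of the components of $c_n\cap Y$ are therefore local quasi-geodesics in $\wt X_n$, with fixed constants, on a scale that tends to infinity. By the local-to-global principle they are uniform quasi-geodesics. If $c_n\subset Y$ for infinitely many $n$, this contradicts the bound on translation lengths.

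So assume that $c_n$ crosses $\partial Y$. Consider the map $f_{c_n}$ and the edge path $a_1b_1\cdots a_rb_r$ of Section \ref{straight}. The straightened edges $a_i$ have length at least $T_n$, where $T_n\to\infty$, and each lies at bounded Hausdorff distance from the corresponding arc $\alpha_i$.

Lift $j$ periods of the edge path to $\wt X_n$, and close up with one geodesic segment. For $n$ fixed and $j$ large, this last side has length at most $Cj$. Apply Lemma \ref{polygon} to the resulting $(2rj+1)$-gon, with $\xi=T_n/3$. The three classes are the lifts of the $a_i$, the lifts of the $b_i$, and the last side. For large $n$, we find that a lift of some $a_i$ stays close to a different edge of the lifted path along a length that tends to infinity.

Let $\wt Y$ and $\wt Z$ be the lifted pieces of $S$ containing these two edges. They are distinct, because a lift of $c_n$ crosses each lift of a component of $\partial Y$ at most once. Let $\wt\alpha\subset\wt Y$ be the lift of $\alpha_i$. We obtain points $y_1,\dots,y_q$ on $\wt\alpha$, at mutual distance at least $1$ in $\wt S$, and points $y'_1,\dots,y'_q$ in the image of $\wt Z$, such that $d_{\wt X_n}(y_l,y'_l)\leq C$ and $q\to\infty$.

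Fix $o\in\wt Y$. Each $y_l$ is at bounded distance in $\wt S$ from $u_l\,o$ for some $u_l\in{\rm Stab}(\wt Y)$. The $y_l$ are uniformly thick, so by Lemma \ref{packing}(b) the $y'_l$ are too. By Lemma \ref{surfaces}(a), each $y'_l$ is therefore close to $v_l\,w$, where $v_l\in{\rm Stab}(\wt Z)$ and $w$ is one of boundedly many points. Then $d(o,u_l^{-1}v_l\,w)\leq C$. By Lemma \ref{packing}(a), the pair $(w,u_l^{-1}v_l)$ takes a bounded number of values. So it is constant on a set of indices whose size tends to infinity.

For $l$ and $l'$ in this set, the element $u_lu_{l'}^{-1}=v_lv_{l'}^{-1}$ preserves both $\wt Y$ and $\wt Z$. It therefore preserves the boundary line $\beta$ of $\wt Y$ that faces $\wt Z$. Thus all the corresponding points $y_l$ are at the same distance from $\beta$ in $\wt S$, up to a bounded error. In the hyperbolic plane, this forces the geodesic $\wt\alpha$ to run arbitrarily close to $\beta$ for an arbitrarily long time. That is impossible, since $\alpha_i$ enters the collar of $\partial Y$ only perpendicularly.
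\end{proof}

\subsection{The domain of discontinuity}

Let $\Omega_n$ and $\Omega_\infty$ be the domains of discontinuity of $\rho_n$ and $\rho_\infty$.

\begin{lemma}\label{domain}
After passing to a subsequence, every compact subset of $\Omega_\infty$ lies in $\Omega_n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $F_0\subset S$ be a moderate side of $\Gamma$. Let $u_n:\Hp^2\to\Omega_n$ be a lift of the universal covering of $(S,m_n)$. Normalize it so that the Fuchsian representations of $\pi_1(F_0)$ converge to the one uniformizing $(F_0,m)$. The $u_n$ omit three points that converge to distinct limits. So a subsequence converges locally uniformly to a map $u$, equivariant with respect to $\rho_\infty|_{\pi_1(F_0)}$.

The image of $\pi_1(F_0)$ in $\pi_1(M)$ is non-elementary, since it is the stabilizer of a component of the domain of discontinuity of $N$. Hence $u$ is not constant. By Hurwitz's theorem $u$ omits the loxodromic fixed points of $\rho_\infty$. Being open, it takes values in $\Omega_\infty$. Doing this for every moderate side gives a holomorphic map
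$$\bar u:F\longrightarrow\Omega_\infty/\rho_\infty(\pi_1(M)).$$

This map is injective. Indeed, if $\bar u(y)=\bar u(y')$, Hurwitz's theorem provides $y_n\to y$ such that $y_n$ and $y'$ correspond to the same point of $(\Sigma,m_n)$. These surfaces converge geometrically to $(F,m)$, so $y=y'$.

An injective holomorphic map between surfaces of finite type extends over the punctures. No puncture of $F$ is filled in, because the curves of $P$ are non-trivial in $\pi_1(M)$. So $\bar u$ is an isomorphism onto a union of components. By Lemma \ref{degenerate}, the moderate sides of $\Gamma_\infty$ are disjoint from the immoderate sides of $\Gamma$. Their total Euler characteristic is therefore at most $|\chi(F)|$ in absolute value, and $\bar u$ is onto. In particular $\Omega_\infty=\emptyset$ if $F=\emptyset$.

Every point of $\Omega_\infty$ thus lies in the image of a map $\rho_\infty(t)\circ u$, with $t\in\pi_1(M)$. By Hurwitz's theorem, a neighborhood of that point lies in the image of $\rho_n(t)\circ u_n$ for all large $n$.
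\end{proof}

\begin{proof}[Proof of Proposition \ref{nearby}]
Every limit point of $\rho_\infty$ is a limit of limit points of the $\rho_n$, since loxodromic fixed points are dense. Together with Lemma \ref{domain}, this shows that the limit sets converge. By (K6), the convergence is strong.
\end{proof}

\subsection{From local to global}

\begin{proposition}\label{global}
If $\{z_n\}\subset\MP(M)$ and $\{\E(z_n)\}$ converges to $\Gamma$, then $\{z_n\}$ converges to $x$.
\end{proposition}

\begin{proof}
Suppose not. By Corollary \ref{covering}, there is a closed neighborhood ${\cal V}\subset{\cal U}$ of $x$ that projects homeomorphically onto a closed subset of $\SH(M)$ and that contains no $z_n$, after passing to a subsequence. There is also a sequence $\{z_n'\}\subset\MP(M)\cap{\rm int}({\cal V})$ converging to $x$. By Proposition \ref{continuous}, $\{\E(z'_n)\}$ converges to $\Gamma$.

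By Lemma \ref{teich}(b), we can join $\E(z_n')$ to $\E(z_n)$ by a path in $O_{j(n)}$, where $j(n)\to\infty$. By (K3) this path lifts to $\MP(M)$. The lift meets the frontier of ${\cal V}$ at a point $z_n''$, and $\{\E(z_n'')\}$ converges to $\Gamma$.

By Proposition \ref{nearby}, the holonomies of the $z_n''$ have a strongly convergent subsequence. By the choice of ${\cal V}$, the corresponding $z_n''$ converge to a point $x''$ of the frontier of ${\cal V}$. Proposition \ref{continuous}, applied at $x''$, and Lemma \ref{teich}(c) give $\E(x'')=\Gamma$. By (K1), $x''$ and $x$ have the same holonomy. Since ${\cal V}$ projects injectively, $x''=x$. This is a contradiction, because $x$ lies in the interior of ${\cal V}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a distance on $\SI(M)$ and a distance on $[0,\infty]$, and enumerate the closed curves of $F$. Let $\{x_n\}$ be any sequence in $\SI(M)$. Apply Lemma \ref{teich}(a) to $\E(x_n)$, and Proposition \ref{global} at the point $x_n$. We obtain $z_n\in\MP(M)$ such that:
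\begin{enumerate}[-]
\item $z_n$ is within $1/n$ of $x_n$;
\item the lengths of the first $n$ curves in $\E(z_n)$ and in $\E(x_n)$ are within $1/n$ of each other;
\item for each immoderate side $Y$ of $\Gamma$, the projections $\pi_Y(\E(z_n))$ and $\pi_Y(\E(x_n))$ either are at uniformly bounded distance or have Gromov product at least $n$.
\end{enumerate}
Then $x_n\to x$ if and only if $z_n\to x$, and $\E(x_n)\to\Gamma$ if and only if $\E(z_n)\to\Gamma$. By Propositions \ref{continuous} and \ref{global}, these conditions are all equivalent.

Taking constant sequences shows that $\E$ is injective. Its image is given by (K2), and the last assertion of the theorem is Corollary \ref{covering}.
\end{proof}

\section{Self-bumping and local contractibility}\label{contract}

\begin{lemma}\label{dimension}
The space $\SI(M)$ has finite covering dimension.
\end{lemma}

\begin{proof}
Write $P(x)$ for the multicurve of $\E(x)$. For a curve $p$, the set $\{x\mid p\subset P(x)\}$ is closed. Indeed, let $x_n\to x$ with $p\subset P(x_n)$. If $p$ met an immoderate side $Y$ of $\E(x)$ essentially, then $\pi_Y(\E(x_n))$ would be bounded. If $p$ met a moderate side essentially, some closed curve in that side would have infinite length in every $\E(x_n)$. Both are excluded by Theorem \ref{main}.

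By Theorem \ref{main} again, $\{x\mid P(x)=P\}$ is a finite union of subspaces of products $\T(F)\times\prod_Y{\cal EL}(Y)$. Ending lamination spaces are finite-dimensional \cite{Ga}, so this set has dimension bounded in terms of $\Sigma$. If $P$ has $k$ components, the set is closed in $D_k=\{x\mid P(x)\text{ has }k\text{ components}\}$. By the countable sum theorem, $D_k$ is finite-dimensional. Finally, $\SI(M)$ is a finite union of sets $D_k$.
\end{proof}

We use the following consequence of theorems of Eilenberg--Wilder and Kuratowski, see \cite[\S2]{To}. Let $A$ be a dense subset of a finite-dimensional separable metric space $B$. Suppose that every neighborhood $U$ of every point of $B$ contains a neighborhood $U'$ of that point such that $U'\cap A$ is contractible in $U\cap A$. Then $B$ is an absolute neighborhood retract, and there is a homotopy of $B$ that starts at the identity and takes values in $A$ at all positive times.

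\begin{proof}[Proof of Theorem \ref{retract}]
Identify $\MP(M)$ with $\T(\Sigma)$. Let $U$ be a neighborhood of $x$, and let $O_j$ be the sets given by Lemma \ref{teich}(b) for $\E(x)$. By Proposition \ref{global}, $O_j\subset U$ for some $j$. By Proposition \ref{continuous}, there is a neighborhood $U'\subset U$ of $x$ with $U'\cap\MP(M)\subset O_{j+1}$. So $U'\cap\MP(M)$ is contractible in $U\cap\MP(M)$.

By Corollary \ref{covering} and Lemma \ref{dimension}, the criterion above applies. It shows that $\SI(M)$ is an absolute neighborhood retract, and it provides the homotopy $H_t$. Since $\T(\Sigma)$ is contractible, so is $\SI(M)$. A contractible absolute neighborhood retract is an absolute retract.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Corollary \ref{covering}, $\SH(\pi_1(M))$ is the disjoint union of the open sets $\SH(M')$. By Theorem \ref{retract}, each is covered by the contractible, locally contractible space $\SI(M')$, with group $\Mod_0(M')$. This proves all the assertions but the last.

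Let $U$ be a connected open set. It is path connected, and density is (K4). Join two geometrically finite, minimally parabolic points of $U$ by a path in $U$, and lift the path to $\SI(M')$. Apply $H_t$ to the lift, with $t$ small, positive in the interior of the path and zero at its endpoints. The new path projects into $U$ and consists of geometrically finite, minimally parabolic representations.
\end{proof}

\section{The action of $\Out(\pi_1(M))$}\label{action}

\begin{proof}[Proof of Theorem \ref{proper}]
Suppose that $\{\rho_n\}$ and $\{\rho_n\circ\phi_n\}$ converge in $\SH(\pi_1(M))$, to $\rho$ and $\rho'$, and that the outer classes of the $\phi_n$ are pairwise distinct. By Proposition \ref{unknot}, for large $n$ the manifold $N_{\rho_n}$ contains standard cores $K_n$ and $K_n'$ that are nearly isometric copies of fixed cores of $N_\rho$ and $N_{\rho'}$.

Assume that $K_n$ and $K_n'$ meet for infinitely many $n$, and take base points in the intersection. After passing to a subsequence and choosing representatives of the $\phi_n$, both sequences of representations converge without any further conjugation. Since $\{\rho_n\}$ converges strongly, for each generator $t$ there is $t'\in\pi_1(M)$ such that $\rho_n(\phi_n(t))\to\rho(t')$. By uniform discreteness, $\phi_n(t)=t'$ for large $n$. So $\{\phi_n\}$ is eventually constant, a contradiction.

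Hence, for some $n$, the core $K_n'$ lies in a component $S\times(0,\infty)$ of $N_{\rho_n}-K_n$. The isomorphism $\pi_1(K_n')\to\pi_1(N_{\rho_n})$ then factors through $\pi_1(S)$, so $\pi_1(M)$ is a retract of $\pi_1(S)$. A proper subgroup of finite index in $\pi_1(S)$ has larger rank, and cannot be a retract. A subgroup of infinite index is free. So $\pi_1(M)$ is free or is isomorphic to $\pi_1(S)$.

Conversely, each of these groups is the fundamental group of a compact orientable surface that carries a pseudo-Anosov map $\phi$. The mapping torus of $\phi$ is hyperbolic \cite{Th2}. Its fibre subgroup defines a point of $\SH(\pi_1(M))$ fixed by the outer class of $\phi$, which has infinite order.
\end{proof}

\end{document}
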